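# Choosing points on smooth plane curves of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(d,n)$ for which one can continuously choose $n$ distinct points on every smooth complex plane curve of degree $d$. This is possible exactly when $d=3$ and $n\equiv 0,9,27,36,72,81,99\pmod{108}$. For cubics we also classify the choices. There is exactly one for $n=9,27,36$, and there are infinitely many for every other possible $n$. This answers Farb's continuous point-choosing question for plane curves.

## 1. Introduction

Let $\mathcal X_d$ be the space of smooth curves of degree $d$ in $\mathbb P^2=\mathbb{CP}^2$, and let $\mathcal E_d\to\mathcal X_d$ be the universal curve. An *$n$-multisection* is a continuous choice of $n$ distinct unordered points on each curve. We identify it with a subset $D\subset\mathcal E_d$, which is an $n$-sheeted cover of $\mathcal X_d$. It is *connected* if $D$ is connected.

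Two multisections are *isotopic* if they are homotopic through multisections. They are *weakly homotopic* if, after an isomorphism of covers, their inclusions into $\mathcal E_d$ are homotopic over $\mathcal X_d$. Points may collide during a weak homotopy. This weaker relation is the one used by Yao [Y].

Farb [F, Question 3.1] asked when multisections exist and when they are unique.

On a cubic, take a flex as origin. The set of points $x$ for which $3x$ has exact order $j$ does not depend on the flex. It has $9J_2(j)$ elements, where $J_2(j)=j^2\prod_{p\mid j}(1-p^{-2})$. Finite unions of these sets are the *torsion multisections*, due to Maclaurin, Cayley and Gattazzo (see [C]).

### Previous results

The following were known for $d=3$.

- Chen [C] proved that $9\mid n$.
- Banerjee and Chen [BC] proved uniqueness for $n=9$ and nonexistence for $n=18$. Their constructions give every $n\equiv 0,9,27,36,72,81,99\pmod{108}$. They found multisections not homotopic to torsion ones, the smallest with $n=216$.
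- McMullen [BC, Appendix] proved that every algebraic multisection is a torsion multisection.
- Yao [Y] excluded $n\equiv18\pmod{36}$ and proved uniqueness up to weak homotopy for $n=27$. Yao also showed that a connected multisection has $n=9$, $n=27$ or $36\mid n$.

This left open $n\equiv45,63\pmod{108}$ and, for connected multisections, $n\equiv36\pmod{108}$. I know of no earlier result for $d\ge4$, where even the case $n=1$ is stated as a conjecture in [F, Conjecture 3.2].

### New results

**Theorem A.** *Let $d,n\ge1$. The universal curve $\mathcal E_d\to\mathcal X_d$ has an $n$-multisection if and only if*
$$d=3\quad\text{and}\quad n\equiv0,9,27,36,72,81\text{ or }99\pmod{108}.$$
*Each such $n$ is the degree of a torsion multisection. Thus a continuous $n$-multisection exists if and only if an algebraic one does.*

The new content is nonexistence for all $n$ when $d\geq4$, and for the two remaining residue classes when $d=3$.

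Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. Let $C_4,C_6\subset \mathrm{SL}_2(\mathbb Z)$ be the stabilizers of $i$ and $e^{\pi i/3}$ in the upper half-plane $\mathbb H$. Let $\mathcal P_m$ be the space of paths $\gamma:[0,1]\to\mathrm{UConf}_m(\mathbb T)$ of $m$-point subsets such that $-\gamma(s)=\gamma(s)$ for all $s$, the set $\gamma(0)$ is $C_4$-invariant, and $\gamma(1)$ is $C_6$-invariant.

**Theorem B.** *Let $d=3$.*

1. *Isotopy classes of $9m$-multisections are in bijection with $\pi_0\mathcal P_m$.*
2. *For $n=9,27,36$ there is exactly one isotopy class. For every other $n$ in Theorem A, starting with $n=72$, there are infinitely many weak homotopy classes.*
3. *A connected $n$-multisection exists if and only if $n=9$, $n=27$, or $n\equiv0,72\pmod{108}$.*

**Sources of ideas.** Finite automorphism groups of cubics were first used as obstructions in [C], and the element $-1$ is central to [Y]. Euler class obstructions appear in [BC]. Canonical reduction systems were applied to section problems by Chen and Salter [CS1, CS2]. Our proofs do not use the theorems of these papers.

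## 2. A lifting lemma

**Lemma 1.** *Let $Y\to B$ be a fibre bundle of connected manifolds with connected aspherical fibre $A$, and suppose $\pi_1A\to\pi_1Y$ is injective. Let $g:X\to B$ be a map from a connected CW complex. Then lifts of $g$, up to homotopy through lifts, correspond bijectively to $\pi_1A$-conjugacy classes of homomorphisms $\pi_1X\to\pi_1Y$ lifting $g_*$.*

*Proof.* The natural map from $Y\to B$ to $K(\pi_1Y,1)\to K(\pi_1B,1)$ is an equivalence on homotopy fibres, so the resulting square is a homotopy pullback. For Eilenberg–MacLane spaces the statement is standard. ∎

The injectivity hypothesis holds whenever $\pi_1A$ has trivial centre.

## 3. Cubics

### 3.1 Classification

Let $\Gamma=\mathbb T[3]\rtimes\mathrm{SL}_2(\mathbb Z)$, acting affinely on $\mathbb T$. A *marking* of a smooth cubic $C$ is an orientation-preserving real-affine isomorphism $\mathbb T\to C$ taking $0$ to a flex. Marked cubics form a principal $\Gamma$-bundle $\hat{\mathcal X}\to\mathcal X_3$, and $\mathcal E_3=\hat{\mathcal X}\times_\Gamma\mathbb T$.

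Identify $\mathbb H$ with the space of positively oriented linear complex structures on $\mathbb R^2$. A marked cubic amounts to such a structure together with an embedding of $\mathbb T$ in $\mathbb P^2$ by the complete linear system $|3\cdot 0|$. So the $\Gamma$-equivariant map $\hat{\mathcal X}\to\mathbb H$ is a principal $\mathrm{PGL}_3(\mathbb C)$-bundle. This gives an exact sequence (compare [DL])
$$1\to\mathbb Z/3\to\pi_1\mathcal X_3\to\Gamma\to1.$$

Let $A=\mathrm{UConf}_n(\mathbb T)$. It is an aspherical manifold [FN], so $\pi_1A$ is torsion-free. Let $\tilde\Gamma$ be the group of pairs consisting of an element of $\Gamma$ and a lift of its action to the universal cover $\tilde A$. It is an extension of $\Gamma$ by $\pi_1A$.

Multisections are sections of $\hat{\mathcal X}\times_\Gamma A$, whose fundamental group is $\pi_1\mathcal X_3\times_\Gamma\tilde\Gamma$. A homomorphism $\pi_1\mathcal X_3\to\tilde\Gamma$ over $\Gamma$ sends $\mathbb Z/3$ into $\pi_1A$, and therefore kills it. Lemma 1 gives a bijection
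$$\{\text{isotopy classes of }n\text{-multisections}\}\longleftrightarrow\{\text{splittings }\phi:\Gamma\to\tilde\Gamma\}/\pi_1A.\tag{1}$$

**Lemma 2.** *For every finite subgroup $K\subset\tilde\Gamma$, the fixed set $\tilde A^K$ is nonempty and contractible.*

*Proof.* Translations give a free action of $\mathbb R^2$ on $\tilde A$. The space $\mathbb H\times(\tilde A/\mathbb R^2)$ is the Teichmüller space $\mathcal T_{1,n}$, since both are the universal cover of the moduli space of $n$-pointed genus one curves with a positive basis of $H_1$. The group $\tilde\Gamma$ acts on it by mapping classes.

The sum map $A\to\mathbb T$ lifts to a map $\tilde A\to\mathbb R^2$. This lift is equivariant for an affine action of $\tilde\Gamma$ on $\mathbb R^2$, and translation by $v$ changes its value by $nv$. Hence there is an equivariant homeomorphism
$$\mathbb H\times\tilde A\cong\mathcal T_{1,n}\times\mathbb R^2.$$

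A finite group of mapping classes has a nonempty contractible fixed set in Teichmüller space. This follows from Kerckhoff's realization theorem [K]; see [JW, Proposition 2.3]. The same holds for a finite affine group acting on $\mathbb R^2$. So $\mathbb H^K\times\tilde A^K$ is nonempty and contractible, and hence so is $\tilde A^K$. ∎

Let $\alpha\subset\mathbb H$ be the geodesic arc from $i$ to $e^{\pi i/3}$. Its $\mathrm{SL}_2(\mathbb Z)$-translates form the Bass–Serre tree $\mathcal Y$ of
$$\mathrm{SL}_2(\mathbb Z)=C_4*_{\{\pm1\}}C_6,$$
and $\mathbb H$ retracts equivariantly onto $\mathcal Y$. A $\Gamma$-equivariant map $\mathcal Y\to A$ therefore defines a multisection, by composition with $\hat{\mathcal X}\to\mathbb H\to\mathcal Y$.

**Proposition 3.** *This construction is a bijection from equivariant homotopy classes of equivariant maps $\mathcal Y\to A$ to isotopy classes of $n$-multisections.*

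*Proof.* An equivariant map $\mathcal Y\to A$ lifts to $\tilde A$, and the lift is $\phi$-equivariant for a unique splitting $\phi$. Changing the lift conjugates $\phi$ by an element of $\pi_1A$. The class of $\phi$ is the one that (1) attaches to the multisection.

Conversely, fix $\phi$. Put $K_j=\phi(\mathbb T[3]\rtimes C_j)$ for $j=2,4,6$, where $C_2=\{\pm1\}$. By restriction to $\alpha$, a $\phi$-equivariant map $\mathcal Y\to\tilde A$ is the same as a path in $\tilde A^{K_2}$ from $\tilde A^{K_4}$ to $\tilde A^{K_6}$. By Lemma 2, the space of such paths is nonempty and path-connected. ∎

The group $\mathbb T[3]$ acts trivially on $\mathcal Y$. So every configuration in the image of an equivariant map is $\mathbb T[3]$-invariant, and is a full preimage under multiplication by $3$. Thus $n=9m$, and restriction to $\alpha$ identifies the space of equivariant maps with $\mathcal P_m$. This proves **Theorem B(1)**.

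### 3.2 The possible degrees

Let $\gamma\in\mathcal P_m$, and let $\Omega$ be its set of $m$ strands. The element $-1$ permutes the strands by a permutation independent of $s$. A fixed strand stays at one point of $\mathbb T[2]$, and the other strands avoid $\mathbb T[2]$.

Hence $\gamma(s)\cap\mathbb T[2]$ is independent of $s$. It is invariant under $C_4$ and $C_6$, and so under $\mathrm{SL}_2(\mathbb Z)$. The orbits of this group on $\mathbb T[2]$ have sizes $1$ and $3$.

Let $\Omega'$ be the set of strands avoiding $\mathbb T[2]$. The group $C_4$ acts freely on $\mathbb T\setminus\mathbb T[2]$, so $|\Omega'|\equiv0\pmod4$. The group $C_6$ acts freely there except on one orbit of size two, consisting of the nonzero fixed points of its subgroup of order three. So $|\Omega'|\equiv0$ or $2\pmod6$. Together these give $|\Omega'|\equiv 0$ or $8\pmod{12}$. Therefore
$$m=\epsilon_1+3\epsilon_2+|\Omega'|,\qquad|\Omega'|=8\epsilon_3+12k,\qquad\epsilon_i\in\{0,1\},\ k\ge0.\tag{2}$$
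Thus $m\equiv0,1,3,4,8,9$ or $11\pmod{12}$, which is the condition in Theorem A.

Conversely, we show that each number $m$ as in (2) is a sum of values $J_2(j)$ with distinct $j$. We have $J_2(1)=1$, $J_2(2)=3$ and $J_2(3)=8$. For $j\ge4$, put $a_j=J_2(j)/12$. This is an integer, because $C_4$ and $C_6$ act freely on the points of order $j$.

The values $a_4,\dots,a_8$ are $1,2,2,4,4$. Since $\prod_p(1-p^{-2})>1/2$, we have $j^2/24<a_j\le j^2/12$. For $j\ge9$ this gives
$$a_{j-1}+\dots+a_{j-4}>\frac{4j^2-20j+30}{24}\ge\frac{j^2}{12}\ge a_j.$$
So $a_j\le1+\sum_{4\le i<j}a_i$ for all $j\ge4$. By induction, the subset sums of $a_4,\dots,a_j$ include every integer from $0$ to their total. Hence every $k\geq 0$ occurs. This proves **Theorem A for $d=3$**.

### 3.3 Connected multisections

The group $C_4$ acts on $\Omega$ through the initial points of the strands, and $C_6$ acts through their final points. The two actions agree on $\pm1$, so $\mathrm{SL}_2(\mathbb Z)$ acts on $\Omega$. This set is the quotient by $\mathbb T[3]$ of the $\Gamma$-set of sheets of the multisection $D$. So the components of $D$ correspond to the orbits on $\Omega$.

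If $D$ is connected, then either $\Omega'=\emptyset$ and $m\in\{1,3\}$, or $\Omega'=\Omega$ and $m=8\epsilon_3+12k$. The values $m=1,3$ are realized by the two orbits in $\mathbb T[2]$.

Now let $m=8\epsilon_3+12k>0$. By §3.2 there is $\gamma\in\mathcal P_m$ avoiding $\mathbb T[2]$. Form the bipartite graph with edge set $\Omega/\{\pm1\}$ and vertex set $\Omega/C_4\sqcup\Omega/C_6$. It is connected exactly when $D$ is. The vertices of the first kind have valence two. Among those of the second kind, $2k+\epsilon_3$ have valence three and $\epsilon_3$ have valence one.

At $s=1/2$ we may insert into $\gamma$ any braid of $m/2$ points on the connected surface $(\mathbb T\setminus\mathbb T[2])/\{\pm1\}$. Such braids realize all permutations, so every bipartite graph with these valences occurs. To get a connected one, take the barycentric subdivision of:

- a connected trivalent multigraph with $2k$ vertices, if $\epsilon_3=0$;
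- such a graph with a pendant edge attached at the midpoint of an edge, if $\epsilon_3=1$ and $k>0$;
- a loop with a pendant edge, if $\epsilon_3=1$ and $k=0$.

This proves **Theorem B(3)**.

### 3.4 Uniqueness and its failure

If $m\in\{1,3,4\}$, then (2) forces $\Omega'=\emptyset$ and determines $\epsilon_1,\epsilon_2$. So $\mathcal P_m$ is a single point, and the multisection is unique up to isotopy.

For any other possible $m$, choose $\gamma\in\mathcal P_m$, with multisection $D$. Then $|\Omega'|=2r>0$.

Multiplication by $3$ maps $\mathcal E_3$ to the bundle of groups with fibre $\mathbb T$ on which $\Gamma$ acts through $\mathrm{SL}_2(\mathbb Z)$. So this bundle has a tautological section over $D$. The sequence $0\to\mathbb Z^2\to\mathbb R^2\to\mathbb T\to0$ assigns to the section a class $\kappa(D)\in H^1(D;\mathbb Z^2)$, with twisted coefficients. Weak homotopy preserves this class, up to isomorphism of covers.

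Choose vectors $v_\omega\in3\mathbb Z^2$ for $\omega\in\Omega'$, with $v_{-\omega}=-v_\omega$. Insert at $s=1/2$ a symmetric pure braid in which the strand $\omega$ traverses a loop of class $v_\omega$. To do this, move one pair $\pm\omega$ at a time, avoiding $\mathbb T[2]$ and the other points. Call the resulting multisection $D_v$.

Since $v_\omega\in3\mathbb Z^2$, the preimage of this braid under multiplication by $3$ is also pure. So $D_v$ has the same underlying cover as $D$. By construction, $\kappa(D_v)-\kappa(D)$ is the pullback of the class of $v$, viewed as an $\mathrm{SL}_2(\mathbb Z)$-equivariant cellular $1$-cochain on the forest $\mathcal Y\times\Omega'$.

Stabilizers in this forest are finite, so equivariant cellular cochains compute $H^1_{\mathrm{SL}_2(\mathbb Z)}(\mathcal Y\times\Omega';\mathbb Q^2)$. There are $r$ orbits of edges, all free, so the $1$-cochains have dimension $2r$. A vertex with nontrivial stabilizer has stabilizer of order three, which fixes no nonzero vector. So the $0$-cochains have dimension at most $2(r/2+r/3)<2r$. Hence some $v$ has nonzero rational class.

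Pullback to $H^1(D;\mathbb Q^2)$ is injective. Indeed, on each relevant component of $D$ it is inflation along the surjection from the fundamental group onto the stabilizer of a strand. The classes $\kappa(D_{jv})$, for $j\in\mathbb Z$, are therefore distinct. The cover has only finitely many automorphisms, so they give infinitely many weak homotopy classes. This proves **Theorem B(2)**.

## 4. Degree at least four

Fix $d\ge4$. Cohomology in this section has rational coefficients.

We enlarge the family of smooth curves to a space $M$ by adding a neighbourhood of the nodes of the one-nodal curves. We show that the square of the hyperplane class is nonzero on $M$, and then that a multisection would force it to vanish.

We use two standard facts about a smooth variety $X$ and a dense Zariski open subset $X^\circ$.

- **(F1)** Suppose $X\setminus X^\circ$ has codimension at least $c$. Then $H^k(X)\to H^k(X^\circ)$ is bijective for $k\le2c-2$ and injective for $k=2c-1$. For $k=2c$, its kernel is spanned by the classes of the codimension $c$ components of $X\setminus X^\circ$.
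- **(F2)** (Deligne [D]; see also [PS].) The group $H^k(X)$ has weights at least $k$, and $W_kH^k(X)\to W_kH^k(X^\circ)$ is onto. Pullbacks, and Gysin maps of proper morphisms with the usual Tate twist, are morphisms of mixed Hodge structures. Such morphisms are strict for the weight filtration $W$.

### 4.1 One-nodal curves

Let $V$ be the vector space of ternary forms of degree $d$. Let $U_0\subset V$ consist of the forms defining smooth curves, and $U_1$ of those defining curves whose only singularity is one ordinary node. Put $U=U_0\cup U_1$, and let $p:U_1\to\mathbb P^2$ record the node.

The discriminant hypersurface is irreducible, and $U_1$ is a smooth dense open subset of it. The tangent space $T_FU_1$ consists of the forms vanishing at $p(F)$ [GKZ, Chapter 1]. So $V\setminus U$ is closed of codimension at least two, and $U_1$ is a smooth principal divisor in $U$. Its normal bundle $\lambda=p^*\mathcal O(d)$ is therefore trivial. Writing $h$ for the hyperplane class, we obtain
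$$p^*h=0\quad\text{in }H^2(U_1).\tag{3}$$

Let $\pi:\mathcal C\to U$ be the family of curves, and put $\mathcal C_i=\pi^{-1}(U_i)$. We also write $h$ for the pullback of the hyperplane class to $\mathcal C\subset U\times\mathbb P^2$. Let $\tilde{\mathcal C}_1\to U_1$ be the smooth family of normalizations, with its proper map $\nu:\tilde{\mathcal C}_1\to\mathcal C$.

Let $Q\subset\tilde{\mathcal C}_1$ be the preimage of the nodes. It is an unramified double cover of $U_1$. A point of $Q$ is a form together with an ordering $(\ell_1,\ell_2)$ of the two tangent directions at its node, with $\ell_1$ tangent to the chosen branch. The normal bundle of $Q$ in $\tilde{\mathcal C}_1$ is $\ell_1$. Put $e=c_1(\ell_1)\in H^2(Q)$.

**Lemma 4.** *The variety $Q$ is connected, and $e\ne0$.*

*Proof.* Let $B$ be the variety of triples $(p,\ell_1,\ell_2)$, where $\ell_1\ne\ell_2$ are lines in $T_p\mathbb P^2$. The forms that are singular at $p$, with quadratic part vanishing on $\ell_1$ and $\ell_2$, make up a vector bundle $\mathcal V\to B$. The variety $Q$ is Zariski open in $\mathcal V$, so it is connected.

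The complement of $Q$ is the union of two closed sets. The first is the subbundle where the quadratic part is zero, which is irreducible. The second is the closure of the locus of forms with another singular point $q\ne p$.

The second set is also irreducible. Choose a linear form $L$ with $L(p)=0$ and $L(q)\neq0$. The fibre of $\mathcal V$ contains $L^3F'$ for every form $F'$ of degree $d-3\ge1$. So being singular at $q$ always imposes three independent linear conditions on this fibre. The locus is thus the image of a vector bundle over an irreducible variety.

Both sets are preserved by the involution $\iota$ exchanging $\ell_1$ and $\ell_2$. By (F1), every class in the kernel of $H^2(\mathcal V)\to H^2(Q)$ is $\iota$-invariant.

Now $B$ is an affine line bundle over $\mathbb P(T\mathbb P^2)$, so $h$ and $c_1(\ell_1)$ form a basis of $H^2(\mathcal V)$. We have $\iota^*c_1(\ell_1)=3h-c_1(\ell_1)\neq c_1(\ell_1)$. Hence $c_1(\ell_1)$ is not in the kernel. ∎

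**Lemma 5.** *We have $H^2(\mathcal C)=\mathbb Qh$, and $h^2\ne0$ in $H^4(\mathcal C)$.*

*Proof.* The variety $\{(F,x)\in V\times\mathbb P^2:F(x)=0\}$ is a vector bundle over $\mathbb P^2$. Let $V'\supset U$ be the set of irreducible forms, and let $\mathcal C'$ be the part of this variety over $V'$.

Products of forms of degrees $a$ and $d-a$ have codimension $a(d-a)\ge3$ in $V$. By (F1), $H^4(V')=0$ and $H^k(\mathcal C')=H^k(\mathbb P^2)$ for $k\le4$.

The map $\mathcal C'\to V'$ is flat with integral fibres. So the components of $\mathcal C'\setminus\mathcal C$ are the preimages of the components of $V'\setminus U$. They have codimension at least two. Those of codimension two have classes pulled back from $H^4(V')=0$. Now apply (F1) again. ∎

### 4.2 The space $M$

Let $F\in U_1$ have node $p$, viewed as a line in $\mathbb C^3$. The standard Hermitian metric identifies $T_p\mathbb P^2=\mathrm{Hom}(p,p^\perp)$ with an affine chart centred at $p$. Orthogonal projection onto $p$ identifies $\lambda_F$, the space of degree $d$ forms on $p$, with a line in $V$ transverse to $U_1$.

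The map $(F,\varepsilon)\mapsto F-\varepsilon$, for small $\varepsilon\in\lambda_F$, gives a tubular neighbourhood of $U_1$. In the chart, the curve of $F-\varepsilon$ is $\{f_F=\varepsilon\}$, where $f_F:T_p\mathbb P^2\to\lambda_F$ is the dehomogenization of $F$.

Apply the Morse lemma with parameters to $f_F$. The usual proof, by Taylor's formula and an operator square root, involves no choices, so it works over all of $U_1$. It shows that near the nodes $\pi$ has the form
$$(F,v_1,v_2)\longmapsto(F,v_1v_2),\qquad v_i\in\ell_i,$$
where the Hessian identifies $\ell_1\otimes\ell_2$ with $\lambda_F$.

For a sufficiently small positive smooth function $\rho$ on $U_1$, define
$$\mathcal B=\{|v_1|,|v_2|<2\rho\},\qquad\Theta=\{|v_1|=|v_2|=\rho\},\qquad S=\pi(\Theta),\qquad M=\mathcal C_0\cup\mathcal B.$$
These sets do not depend on the ordering of $\ell_1,\ell_2$. They have the following properties.

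- Since $\lambda$ is trivial, $S\cong U_1\times S^1$.
- The map $\Theta\to S$ is a circle bundle whose fibres are the vanishing cycles.
- The set $\mathcal B$ is open in $\mathcal C$, and $\mathcal B\cap\mathcal C_0$ deformation retracts to $\Theta$.
- The set $\nu^{-1}(\mathcal B)$ is a disc bundle over $Q$.

**Proposition 6.** *We have $H^2(M)=\mathbb Qh$, and $h^2\ne0$ in $H^4(M)$.*

*Proof.* The map $\nu$ identifies $\tilde{\mathcal C}_1\setminus\nu^{-1}(\mathcal B)$ with the closed set $\mathcal C\setminus M$. Apply Poincaré duality with the Borel–Moore homology of this set, in each of the manifolds $\mathcal C$ and $\tilde{\mathcal C}_1$. This gives
$$H^k(\mathcal C,M)\cong H^{k-2}(\tilde{\mathcal C}_1,Q).\tag{4}$$
Under this isomorphism, the map to $H^k(\mathcal C)$ is the map to $H^{k-2}(\tilde{\mathcal C}_1)$ followed by $\nu_*$.

The variety $\tilde{\mathcal C}_1\setminus Q$ is Zariski open in a vector bundle over the complement of the diagonal in $\mathbb P^2\times\mathbb P^2$. The fibre at $(p,x)$ consists of the forms singular at $p$ and vanishing at $x$. The base has $H^1=0$, and its $H^2$ is spanned by the two hyperplane classes. Using (F1), (F2), equation (3) and the connectedness of $Q$, we get
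$$W_1H^1(\tilde{\mathcal C}_1)=0,\qquad W_2H^2(\tilde{\mathcal C}_1)=\mathbb Q\,\nu^*h+\mathbb Q\,[Q].\tag{5}$$

*Degree two.* A fibre of $\tilde{\mathcal C}_1\to U_1$ is a connected smooth projective curve, so its $H^1$ has weight one. By (5) and strictness, $H^1(\tilde{\mathcal C}_1)$ restricts to zero on the fibre. The Leray sequence then gives $H^1(\tilde{\mathcal C}_1)=H^1(U_1)$. This group injects into $H^1(Q)$, because $Q\to U_1$ is a finite cover. Since $Q$ is connected, $H^1(\tilde{\mathcal C}_1,Q)=0$. By (4), $H^2(\mathcal C)\to H^2(M)$ is onto. Lemma 5 gives the first claim.

*Degree four.* Suppose $h^2$ vanishes on $M$. By (4), the pair $(h^2,0)$ lies in the image of the morphism of mixed Hodge structures
$$H^2(\tilde{\mathcal C}_1)\to H^4(\mathcal C)(1)\oplus H^2(Q),\qquad\xi\mapsto(\nu_*\xi,\ \xi|_Q).$$
The pair lies in $W_2$. By strictness and (5), it is the image of some $\xi=a\,\nu^*h+b\,[Q]$.

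By (3), $0=\xi|_Q=be$. So $b=0$ by Lemma 4. Then $h^2=a\,h\cdot[\mathcal C_1]=0$ in $H^4(\mathcal C)$, because $\mathcal C_1$ is a principal divisor. This contradicts Lemma 5. ∎

### 4.3 Moving the vanishing cycles off a multisection

Suppose an $n$-multisection exists. Pull it back to $U_0$ and approximate it by a smooth one, $D\subset\mathcal C_0$.

**Proposition 7.** *The inclusion $\Theta\to\mathcal C_0$ is homotopic to a map into $\mathcal C_0\setminus D$.*

We use the following facts from Nielsen–Thurston theory [BLM; I; FM, Chapter 13]. A mapping class $f$ of a hyperbolic surface of finite type has a *canonical reduction system*. This is a finite, possibly empty, set of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves. The centralizer of $f$ preserves it up to isotopy. Some power of $f$ is the identity or pseudo-Anosov on each complementary component. Finally, the centralizer of a pseudo-Anosov class is virtually cyclic.

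*Proof.* Fix a base point of $S$. Let $\Sigma$ be the curve over it, let $c\subset\Sigma$ be the vanishing cycle, and put $P=D\cap\Sigma$. The surface $\Sigma$ has genus at least three, and $c$ is nonseparating.

Let $G=\pi_1S$. Its monodromy preserves the isotopy class of $c$ in $\Sigma$. The circle factor of $S$ gives a central element $t\in G$ whose monodromy on $\Sigma$ is the Dehn twist $T_c$. Put $\Pi=\pi_1(\mathcal C|_S)$, so that
$$1\to\pi_1\Sigma\to\Pi\to G\to1$$
is exact. The subgroup $\langle c\rangle$ is its own normalizer in $\pi_1\Sigma$. Hence $\pi_1\Theta$, an extension of $G$ by $\langle c\rangle$, maps isomorphically onto the normalizer $N$ of $\langle c\rangle$ in $\Pi$.

**Step 1.** *No finite-index subgroup of $G$ has a homomorphic lift to $\Pi$ that normalizes a $\pi_1\Sigma$-conjugate of $\langle c\rangle$.*

After conjugation, such a lift lands in $N=\pi_1\Theta$. By Lemma 1, the bundle $\Theta\to S$ then has a section over a finite cover of $S$. Pull back along $Q\to U_1\times\{1\}\subset S$. The coordinate $v_1$ identifies the pullback of $\Theta$ with the circle bundle of $\ell_1$. So $e$ vanishes on a finite cover of $Q$. Finite covers are injective on rational cohomology, so this contradicts Lemma 4.

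The multisection lifts the monodromy to a homomorphism $G\to\mathrm{Mod}(\Sigma\setminus P)$. Let $\mathcal R$ be the canonical reduction system of the image of $t$. It is $G$-invariant, because $t$ is central. Let $G_1\subset G$ be the finite-index subgroup fixing each point of $P$ and each oriented curve of $\mathcal R$. Its elements are represented by homeomorphisms preserving each curve of $\mathcal R$ and each complementary component.

**Step 2.** *At most one curve of $\mathcal R$ is isotopic to $c$ in $\Sigma$.*

Two such curves would bound an annulus in $\Sigma$. They are not isotopic in $\Sigma\setminus P$, so the annulus contains a point $x\in P$. The sheet of $D$ through $x$ gives a lift $G_1\to\Pi$, whose conjugation action on $\pi_1(\Sigma,x)$ is the pointed monodromy. This action preserves the fundamental group of the annulus, contradicting Step 1.

**Step 3.** *At least one curve of $\mathcal R$ is isotopic to $c$ in $\Sigma$.*

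Suppose not. Let $\mathcal R'\subset\mathcal R$ consist of the curves that do not bound discs in $\Sigma$. Each is fixed by a nonzero power of $T_c$, so it has geometric intersection number zero with $c$. Isotope $c$ in $\Sigma$ into a component $\Sigma_1$ of $\Sigma\setminus\mathcal R'$. By assumption, $c$ is essential and non-peripheral in $\Sigma_1$.

Remove from $\Sigma_1$ the points of $P$ and the closed discs bounded by curves of $\mathcal R\setminus\mathcal R'$. What remains is a component $\Sigma_0$ of $\Sigma\setminus(P\cup\mathcal R)$. Treat the ends of both surfaces as punctures. Restricting, and then filling in punctures, gives homomorphisms to pure mapping class groups
$$G_1\to\mathrm{PMod}(\Sigma_0)\to\mathrm{PMod}(\Sigma_1).$$

Choose $j>0$ such that $t^j\in G_1$ is the identity or pseudo-Anosov on $\Sigma_0$. Its image in $\mathrm{PMod}(\Sigma_1)$ is $T_c^j\ne1$, so it is pseudo-Anosov. Since $t^j$ is central, a finite-index subgroup $G_2\subset G_1$ acts on $\Sigma_0$ by powers of $t^j$. Hence $G_2$ acts on $\Sigma_1$ by powers of $T_c$.

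Let $\Lambda\subset\pi_1\Sigma$ be the fundamental group of a component of $\Sigma_1\setminus c$. This component is neither a disc nor an annulus. So $\Lambda$ is nonabelian, and it contains a conjugate of $\langle c\rangle$.

The twist $T_c$ acts trivially on $\Lambda$ up to conjugation. So every element of $G_2$ has a lift to $\Pi$ centralizing $\Lambda$. This lift is unique, since $\Lambda$ has trivial centralizer in $\pi_1\Sigma$. The lifts therefore form a homomorphism $G_2\to\Pi$, contradicting Step 1.

**Step 4.** By Steps 2 and 3, exactly one curve $c'\in\mathcal R$ is isotopic to $c$ in $\Sigma$. Its isotopy class in $\Sigma\setminus P$ is therefore $G$-invariant.

The group $\Pi'=\pi_1(\mathcal C|_S\setminus D)$ is an extension of $G$ by the free group $\pi_1(\Sigma\setminus P)$. Let $N'$ be the normalizer of $\langle c'\rangle$ in $\Pi'$. By the invariance of $c'$, the map $N'\to G$ is onto. Its kernel is $\langle c'\rangle$. So $\Pi'\to\Pi$ maps $N'$ isomorphically onto a $\pi_1\Sigma$-conjugate of $N$.

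Inverting this isomorphism gives a homomorphism $\pi_1\Theta\to\Pi'$ over $G$. By Lemma 1, it is induced by a map $\theta:\Theta\to\mathcal C|_S\setminus D$ over $S$. By Lemma 1 again, $\theta$ is homotopic in $\mathcal C|_S$ to the inclusion. ∎

### 4.4 Proof of Theorem A for $d\ge4$

The closed submanifold $D\subset\mathcal C_0$ has real codimension two. Its normal bundle is the restriction of the vertical tangent bundle $T_\pi$. The exact sequence
$$0\to T_\pi\to T\mathbb P^2\xrightarrow{dF}\mathcal O(d)\to0$$
on $\mathcal C_0$ gives $c_1(T_\pi)=(3-d)h$. So the Thom class $\tau\in H^2(\mathcal C_0,\mathcal C_0\setminus D)$ satisfies
$$\tau^2=(3-d)\,h\,\tau\quad\text{in }H^4(\mathcal C_0,\mathcal C_0\setminus D).\tag{6}$$

The open cover $M=\mathcal C_0\cup\mathcal B$ shows that $M$ is the homotopy pushout of $\mathcal C_0\leftarrow\Theta\to\mathcal B$. Replace the left map by the homotopic map $\theta$ of Proposition 7, and let $M'$ be the resulting double mapping cylinder. Then $M'\simeq M$, compatibly with the inclusions of $\mathcal C_0$.

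Since $\theta$ misses $D$, the spaces $M'$ and $M'\setminus D$ are obtained by attaching the same mapping cylinder to $\mathcal C_0$ and to $\mathcal C_0\setminus D$. So restriction is an isomorphism
$$H^*(M',M'\setminus D)\cong H^*(\mathcal C_0,\mathcal C_0\setminus D).$$
Thus $\tau$ extends to this pair and still satisfies (6). Its image $u\in H^2(M')=H^2(M)$ satisfies
$$u\,\bigl(u+(d-3)h\bigr)=0.$$

By Proposition 6, $u$ is a multiple of $h$. On a smooth fibre, $u$ has degree $n$ and $h$ has degree $d$, so $u=\frac nd h$. Hence
$$\frac nd\Bigl(\frac nd+d-3\Bigr)h^2=0\quad\text{in }H^4(M).$$
The coefficient is positive, so this contradicts Proposition 6. ∎

## 5. Lines and conics

For $d=1$, the base is the dual plane, which is simply connected. A multisection would therefore contain a section. This would give a line subbundle of the tautological rank two bundle. But the total Chern class of that bundle is $1-x+x^2$, with $x$ the hyperplane class, and this does not factor as $(1+ax)(1+bx)$ with $a,b\in\mathbb Z$.

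For $d=2$, the $2$-connected group $\mathrm{SL}_3(\mathbb C)$ acts transitively on $\mathcal X_2$ and on $\mathcal E_2$. The identity components of the stabilizers are $\mathrm{PGL}_2(\mathbb C)$ and a Borel subgroup of it, respectively. So $\pi_2\mathcal X_2=\mathbb Z/2$ and $\pi_2\mathcal E_2=\mathbb Z$. For a component $D$ of a multisection, the isomorphism $\pi_2D\to\pi_2\mathcal X_2$ would factor through $\mathbb Z$, which is impossible.

This completes the proof of Theorem A. ∎

## References

- [BC] I. Banerjee and W. Chen, *Choosing points on cubic plane curves: rigidity and flexibility*, arXiv:2101.03824.
- [BLM] J. Birman, A. Lubotzky and J. McCarthy, *Abelian and solvable subgroups of the mapping class groups*, Duke Math. J. 50 (1983).
- [C] W. Chen, *Obstructions to choosing distinct points on cubic plane curves*, Adv. Math. 340 (2018).
- [CS1] L. Chen and N. Salter, *Section problems for configurations of points on the Riemann sphere*, Algebr. Geom. Topol. 20 (2020).
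- [CS2] L. Chen and N. Salter, *The Birman exact sequence does not virtually split*, arXiv:1804.11235.
- [D] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [DL] I. Dolgachev and A. Libgober, *On the fundamental group of the complement to a discriminant variety*, Lecture Notes in Math. 862, Springer, 1981.
- [F] B. Farb, *Rigidity of moduli spaces and algebro-geometric constructions*, arXiv:2302.06369.
- [FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- [FN] E. Fadell and L. Neuwirth, *Configuration spaces*, Math. Scand. 10 (1962).
- [GKZ] I. Gelfand, M. Kapranov and A. Zelevinsky, *Discriminants, Resultants, and Multidimensional Determinants*, Birkhäuser, 1994.
- [I] N. Ivanov, *Subgroups of Teichmüller Modular Groups*, Amer. Math. Soc., 1992.
- [JW] L. Ji and S. Wolpert, *A cofinite universal space for proper actions for mapping class groups*, arXiv:0811.3871.
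- [K] S. Kerckhoff, *The Nielsen realization problem*, Ann. of Math. 117 (1983).
- [PS] C. Peters and J. Steenbrink, *Mixed Hodge Structures*, Springer, 2008.
- [Y] J. Yao, *Rigidity of multisections to the universal cubic plane curve*, arXiv:2607.14128.
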